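\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,url}
\newtheorem{thr}{Theorem}[section]
\newtheorem{lem}[thr]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thr]{Definition}
\newtheorem{pr}[thr]{Problem}
\theoremstyle{remark}
\newtheorem{remr}[thr]{Remark}
\numberwithin{equation}{section}

\def\size{\operatorname{size}}
\def\fid{\operatorname{fid}}
\def\tr{\operatorname{tr}}
\def\F{\mathbb{F}}
\def\K{\mathbb{K}}
\def\eps{\varepsilon}

\begin{document}

\title{The complexity of approximate unitary synthesis}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $U$ be a unitary matrix of order $N=2^n$. Its circuit complexity at precision $\varepsilon$ is the least number of two-qubit gates whose product is within $\varepsilon$ of $U$ in the operator norm. We prove that, for every fixed rational $\varepsilon\in(0,\sqrt2)$, approximating this number within a factor of $N^{1/1000}$ is NP-hard under randomized reductions, even though the input lists all the entries of $U$. The hardness persists with ancillas and with any universal gate set. In particular, the unitary minimum circuit size problem of Chia, Chou, Zhang, and Zhang is NP-hard.
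\end{abstract}

\maketitle

\section{Introduction}

Let $U$ be a unitary operator on $n$ qubits, that is, a unitary matrix of order $N=2^n$. A \textit{gate} is a unitary operator acting on at most two qubits, a \textit{circuit} is a product of gates, and its \textit{size} is the number of factors. We write $\size_\eps(U)$ for the least size of a circuit $C$ on $n$ qubits such that $\|U-C\|\leqslant\eps$ in the operator norm. This is the standard measure of the cost of a quantum transformation, and it is the quantity that a quantum compiler tries to minimize; see~\cite{Aar, NC}. We fix a rational number $\eps\in(0,\sqrt2)$ and study the following question.

\begin{pr}\label{prob} (UNITARY CIRCUIT SIZE.) Given all the entries of a unitary matrix $U$ and an integer $s$. Is $\size_\eps(U)\leqslant s$?
\end{pr}

This is a quantum counterpart of the minimum circuit size problem for truth tables. Chia, Chou, Zhang, and Zhang~\cite{CCZZ} introduced it under the name UMCSP, in a form that allows ancillas and measures the error by fidelity. They gave cryptographic evidence of its hardness and left its NP-hardness open. They did prove NP-hardness, under randomized reductions and for particular gate sets, of the analogous problem for multi-output Boolean functions, extending the classical result of~\cite{ILO}. Another classical variant, that of partial Boolean functions, was proved NP-hard under randomized reductions by Hirahara~\cite{Hir}.

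More is known if the input is succinct. Minimizing Clifford and CNOT circuits is NP-complete~\cite{Jor, KK, QTSS}, and the approximate optimization of a given circuit is PP-hard~\cite{KPP}. The inputs of these problems have length polynomial in $n$, whereas an efficient algorithm for Problem~\ref{prob} may spend time $2^{O(n)}$.

We prove that Problem~\ref{prob} and UMCSP are NP-hard under randomized reductions. In fact, the optimal size is hard to approximate within a fixed power of $N$, which is a factor exponential in the number of qubits. Every unitary matrix has a circuit of size $O(N^2n^3)$, see~\cite{Bar}, so the factor is best possible up to the value of the exponent.

\section{Circuits with ancillas}

Our lower bounds hold in a more permissive model, which we describe before stating the result. A circuit $C$ \textit{with ancillas} acts on the $n$ input qubits and any number of further qubits, which start in the state $|0\rangle$ and are discarded at the end. This defines a quantum channel $\Phi_C$ on $n$ qubits. The \textit{fidelity} of $C$ with $U$ is
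$$\fid(U,C)=\min_{\|x\|=1}\,\langle Ux,\Phi_C(xx^*)\,Ux\rangle^{1/2}.$$
If $C$ has no ancillas and $\|U-C\|\leqslant\eps$, then $\operatorname{Re}\langle Ux,Cx\rangle\geqslant1-\eps^2/2$ for all unit vectors $x$, so $\fid(U,C)\geqslant 1-\eps^2/2$.

\begin{thr}\label{main}
There is a randomized polynomial-time algorithm that maps a $3$-CNF formula $\varphi$ to a rational orthogonal matrix $U$ of order $N=2^n$ and a positive integer $s\leqslant N$ with the following properties.

(a) If $\varphi$ is satisfiable, then some circuit $C$ of size at most $s$, without ancillas, satisfies $\|U-C\|\leqslant\eps-1/N$.

(b) If $\varphi$ is unsatisfiable, then, with probability at least $2/3$, every circuit $C$ of size at most $N^{1/1000}s$, with any number of ancillas, has $\fid(U,C)\leqslant1-\eps^2/2-1/N$.
\end{thr}

So no polynomial-time algorithm approximates $\size_\eps$ within $N^{1/1000}$ unless $\mathrm{NP}\subseteq\mathrm{BPP}$.

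\begin{remr}\label{gates}
Fix a finite universal gate set that is closed under inverses. By the Solovay--Kitaev theorem~\cite[Appendix 3]{NC}, the circuit in (a) is approximated within $1/N$, up to a global phase, by $s\cdot n^{O(1)}$ gates from this set. Part (b) covers all gates. Hence the hardness holds for this gate set with any exponent less than $1/1000$. This applies to UMCSP, with any number of ancillas and with an inverse polynomial gap between the two fidelity thresholds.
\end{remr}

The paper is organized as follows. Section~3 shows that it is hard to find a path of small rank in a graph whose edges are labelled by vectors. Section~4 collects the facts on circuits that we need. In Section~5, we attach a random orthogonal matrix to a labelled graph and turn a path of small rank into a small circuit. In Section~6, we show that there is no small circuit if all paths have full rank. Section~7 completes the proof of Theorem~\ref{main} and treats the case in which the two fidelity thresholds differ by a constant.

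The plan of hiding long random strings in the instance, and of proving by counting that a good circuit has to store many of them, is taken from Hirahara~\cite{Hir}. In his setting, the unspecified values of a partial function let a circuit choose which strings to store. A unitary matrix has no unspecified entries, and we obtain this freedom from the permitted error.

\section{Paths of small rank}

\begin{defn}
A \textit{labelled graph} is an undirected graph with two distinct terminals $a,b$ and a vector $\ell_e\in\F_2^d$ on every edge $e$. It is \textit{$M$-bounded} if none of $d$, the number of vertices, and the number of edges exceeds $M$. The \textit{rank} of a path is the dimension of the span of its labels.
\end{defn}

The next proof does not use the PCP theorem. Its interpolation step comes from Sudan's decoding algorithm~\cite{Sud}. Tables of values of a polynomial that encodes an assignment were also used to get a polynomial gap for the closest vector problem in~\cite{OAI}.

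\begin{thr}\label{path}
Let $\varphi$ be a $3$-CNF formula with $m$ variables and $m$ clauses, where $m$ is large enough. One can construct in polynomial time an $m^{27}$-bounded labelled graph, with labels in $\F_2^d$ and $d\geqslant m$, such that

(a) if $\varphi$ is satisfiable, then some path from $a$ to $b$ has rank at most $d/m$;

(b) if $\varphi$ is unsatisfiable, then every path from $a$ to $b$ has rank $d$.
\end{thr}

\begin{proof}
\textit{Step 1.} We first put labels on vertices. Set $t=2m^3$ and $D=tm$, and take a field $\F$ of order $q=2^\kappa$ with $17m^8<q\leqslant34m^8$. For $x,z\in\F$, let
$$v(x,z)=(x^iz^j)_{0\leqslant i<D,\;0\leqslant j<t}\in\F^{Dt}.$$
We write $(i,\beta)$ for the literal which says that the $i$th variable equals $\beta\in\{0,1\}$.

For $x\in\F\setminus\{0\}$, $y\in\F$, and a literal $(i,\beta)$, the graph $G(x,y,i,\beta)$ has a vertex with label $v(x,z)$ for every $z\in\F$, and two terminals with zero labels. We join $z$ to $z+x^l$ for all $l\in\{1,\ldots,m\}\setminus\{i\}$. We join the first terminal to the vertex $\beta x^i$ and the second terminal to the vertex $y$.

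Given $x,y$, and a clause, connect in parallel the graphs $G(x,y,i,\beta)$ corresponding to the literals of the clause. Connect the results in series over all clauses, then in parallel over all $y$, and finally in series over all $x\neq0$. Let $a,b$ be the terminals of the resulting graph. A path from $a$ to $b$ selects one value $y(x)$ for every $x$. For every $x$ and every clause, it crosses $G(x,y(x),i,\beta)$ for some literal $(i,\beta)$ of that clause.

\textit{Step 2.} Let $(\beta_1,\ldots,\beta_m)$ satisfy $\varphi$, and put $Y=\sum_l\beta_lX^l$. Choose a true literal $(i,\beta_i)$ in every clause, and pass from $\beta_iX^i$ to $Y$ by adding the missing monomials one at a time. At most $m^2$ polynomials occur in total. Their values at the points $x\neq0$ trace a walk from $a$ to $b$ with $y(x)=Y(x)$.

If $P$ is one of these polynomials, then the coordinates of $v(x,P(x))$ are polynomials in $x$ of degree less than $D+tm=2D$. So the vectors $v(x,P(x))$, taken over all $x$, span a space of dimension at most $2D$. The labels on our walk, and hence on a path contained in it, span a space of dimension at most $2Dm^2=Dt/m$.

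\textit{Step 3.} Conversely, assume that the labels on some path from $a$ to $b$ do not span $\F^{Dt}$. Then there is a nonzero polynomial $Q(X,Z)$ with $\deg_XQ<D$ and $\deg_ZQ<t$ such that $Q(x,z)=0$ whenever the path visits the vertex $z$ of a graph $G(x,\cdot,\cdot,\cdot)$.

Let $\Lambda$ be the set of all $P$ in the $\F_2$-span of $X,\ldots,X^m$ for which $Q(X,P(X))$ is the zero polynomial. We have $|\Lambda|<t$, so the set
$$\Lambda^+=\{0\}\cup\{P+X^l:\ P\in\Lambda\cup\{0\},\ 1\leqslant l\leqslant m\}$$
has at most $tm+1$ elements. Consider the polynomials $Q(X,P(X))$ with $P\in\Lambda^+\setminus\Lambda$ and the differences of distinct elements of $\Lambda$. All of them are nonzero, and together they have at most $2D(tm+1)+t^2m\leqslant16m^8$ roots. Fix an $x\neq0$ that is not among these roots.

\textit{Step 4.} Take any clause, and let $z_0=\beta x^i,z_1,\ldots,z_h=y(x)$ be the nonterminal vertices by which the path crosses the corresponding graph $G(x,y(x),i,\beta)$. Put $P_0=\beta X^i$. If $z_{j+1}=z_j+x^l$ with $l\neq i$, put $P_{j+1}=P_j+X^l$. Then $P_j(x)=z_j$, so $Q(x,P_j(x))=0$ for all $j$. By the choice of $x$, the inclusion $P_j\in\Lambda^+$ implies $P_j\in\Lambda$, which in turn implies $P_{j+1}\in\Lambda^+$. Since $P_0\in\Lambda^+$, we get $P_h\in\Lambda$.

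The coefficient of $X^i$ in $P_h$ is $\beta$. Also, $P_h$ is the only element of $\Lambda$ whose value at $x$ is $y(x)$, so it does not depend on the clause. Hence the coefficients of $P_h$ satisfy every clause of $\varphi$.

\textit{Step 5.} It remains to move the labels to the edges. Fix a basis $f_1,\ldots,f_\kappa$ of $\F$ over $\F_2$, and identify $\F^{Dt}$ with $\F_2^d$, where $d=\kappa Dt$. Subdivide every edge whose ends have labels $v,v'$ into $2\kappa$ edges with labels $f_jv$ and $f_jv'$. The $\F_2$-span of the new labels on a path from $a$ to $b$ equals the $\F$-span of the old ones. So (a) follows from Step~2, and (b) follows from Steps~3 and~4. The graph has $O(q^3m^2\kappa)=O(m^{26}\log m)$ vertices and edges.
\end{proof}

\section{Auxiliary results on circuits}

The statements of this section are standard. For the first one, see Sections~7 and~8 of~\cite{Bar}, or Section~4.5 of~\cite{NC}.

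\begin{lem}\label{synth}
The following operators on $n$ qubits have exact circuits without ancillas. A one-qubit gate controlled by prescribed values of any other qubits has a circuit of size $O(n^2)$. A unitary operator that fixes all but $h$ standard basis vectors has a circuit of size $O(h^2n^3)$.
\end{lem}

\begin{lem}\label{lip}
If $J,J'$ are skew-Hermitian matrices and $\|J-J'\|\leqslant\tau\leqslant\pi$, then $\|\exp J-\exp J'\|\leqslant2\sin(\tau/2)$.
\end{lem}

\begin{proof}
For a unit vector $x$, the curve $\exp(-tJ)\exp(tJ')x$, $0\leqslant t\leqslant1$, lies on the unit sphere and has speed at most $\tau$. So the chord between its ends has length at most $2\sin(\tau/2)$.
\end{proof}

\begin{lem}\label{net}
For $S\geqslant1$ and $0<\zeta\leqslant1/2$, there is a family of $((n+S)/\zeta)^{O(S)}$ channels on $n$ qubits with the following property. For every circuit $C$ of size at most $S$ with ancillas, some $\Phi$ in the family satisfies $\|\Phi_C(\rho)-\Phi(\rho)\|_1\leqslant\zeta\tr\rho$ for all positive semidefinite $\rho$.
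\end{lem}

\begin{proof}
At most $2S$ ancillas are touched, so every gate has at most $(n+2S)^2$ possible positions. Replace the gates by the nearest elements of a $\zeta/(2S)$-net in the group $U(4)$. Such a net can be chosen with $(S/\zeta)^{O(1)}$ elements.
\end{proof}

\begin{lem}\label{list}
Let $\rho$ be positive semidefinite with $\tr\rho\leqslant T$. Let $x_1,\ldots,x_L$ be unit vectors such that $\langle x_i,\rho x_i\rangle\geqslant\gamma>0$ and $|\langle x_i,x_j\rangle|\leqslant\gamma/(2T)$ for $i\neq j$. Then $L\leqslant2T/\gamma$.
\end{lem}

\begin{proof}
The norm of $\sum x_ix_i^*$ equals that of the Gram matrix, which is at most $1+L\gamma/(2T)$. Hence $L\gamma\leqslant\tr(\rho\sum x_ix_i^*)\leqslant T+L\gamma/2$.
\end{proof}

\section{The matrix of a labelled graph}

Define $\theta\in(0,\pi/2)$ by $\eps=2\sin(\theta/2)$, so that $\cos\theta=1-\eps^2/2$. In this section and the next, $\Gamma$ is an $M$-bounded labelled graph, and $M$ is large enough in terms of $\eps$. We denote by $E$ the set of edges of $\Gamma$ and by $V$ the set of its vertices \textit{other than $b$}.

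Let $k$ be the least integer with $2^k\geqslant8M^{17}$, let $\K$ be the field of order $2^k$, and let $\omega$ generate its multiplicative group. As in quantum fingerprinting~\cite{BCWW}, we encode a polynomial $g\in\K[Z]$ by the unit vector
$$[g]=2^{-(k-1)/2}\sum_{0\leqslant z<2^{k-1}}|z\rangle|g(\omega^z)\rangle.$$
Distinct polynomials $g,g'$ of degree less than $M^3$ agree at fewer than $M^3$ points, so
\begin{equation}\label{overlap}
0\leqslant\langle[g],[g']\rangle\leqslant M^3/2^{k-1}\leqslant1/(4M^{14}).
\end{equation}

Put $\lambda=M^2$. A \textit{key} is a tuple $H=(h_1,\ldots,h_d)$ of polynomials in $\K[Z]$ of degree less than $\lambda$. Given a key, we set
$$g_e=\sum_{i=1}^d\ell_e(i)\,h_i\quad(e\in E),\qquad g_*=\sum_{i=1}^dZ^{(i-1)\lambda}h_i,$$
where $\ell_e(i)$ is the $i$th coordinate of $\ell_e$. These polynomials have degree less than $M^3$. The key is determined by $g_*$. It is also determined by the polynomials $g_e$ of any $d$ edges with linearly independent labels.

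We use four registers. The first has $\lceil\log_2(4M)\rceil$ qubits and holds an \textit{index} in the disjoint union $V\cup E\cup V'\cup E'$, where $V',E'$ are copies of $V,E$. The next two hold a vector $[g]$, and the last is a single \textit{flag} qubit. The total dimension $N=2^n$ satisfies
\begin{equation}\label{dim}
M^{34}\leqslant N\leqslant2^{11}M^{35}.
\end{equation}
We write $u_\iota=|\iota\rangle|0\rangle|0\rangle|0\rangle$ for any index $\iota$, and we put
$$\psi_e=|e\rangle[g_e]|0\rangle\quad(e\in E),\qquad\psi_\iota=|\iota\rangle[g_*]|0\rangle\quad(\iota\in V'\cup E').$$
The vectors $u_v$ with $v\in V$ and the vectors $\psi_\iota$ form a real orthonormal system.

The following definition builds on the way in which span programs express connectivity through the incidence matrix of a graph~\cite{BR}.

\begin{defn}\label{matrix}
Let $\tau=\theta-M^{-6}$. Put $\tau_a=\tau+M^{-4}$, and put $\tau_v=\tau$ for the other $v\in V$. For every edge $e$, choose opposite signs $\sigma_{ev}=\pm1$ at its two ends $v$. The operator $A$ is given by
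$$Au_v=\frac1M\sum_{e\ni v}(\sigma_{ev}\psi_e+\psi_{e'})+\sqrt{\tau_v^2-\frac{2\deg v}{M^2}}\;\psi_{v'}\qquad(v\in V),$$
and it vanishes on the orthogonal complement of these $u_v$. We define
$$U(\Gamma,H)=\exp(A-A^\top).$$
\end{defn}

An edge $e=\{v,w\}$ contributes $-M^{-2}$ to $\langle Au_v,Au_w\rangle$ through $\psi_e$ and $M^{-2}$ through $\psi_{e'}$. So the vectors $Au_v$ are pairwise orthogonal, and $\|Au_v\|=\tau_v$. Thus $U=U(\Gamma,H)$ is a product of rotations in orthogonal planes, and
\begin{equation}\label{rot}
Uu_v=\cos\tau_v\cdot u_v+\frac{\sin\tau_v}{\tau_v}\,Au_v\qquad(v\in V).
\end{equation}
Only the rotation at $a$ exceeds the permitted angle $\theta$. The next lemma shows that this excess can be removed by using the polynomials on a single path.

\begin{lem}\label{upper}
Assume that some path $W$ from $a$ to $b$ has rank at most $r$, where $r\geqslant1$. Then, for every key $H$, there is a circuit $C$ of size $O(r\lambda n^3)$, without ancillas, such that $\|U(\Gamma,H)-C\|\leqslant\eps-M^{-6}/2$.
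\end{lem}

\begin{proof}
\textit{Step 1.} Let $A_W$ be $A$ followed by the orthogonal projection onto the span of the $\psi_e$ with $e\in W$. We take $C=\exp(A_W-A_W^\top)$. For $x=\sum_{v\in V}x_vu_v$, put $x_b=0$. The Cauchy--Schwarz inequality gives
$$\|A_Wx\|^2=M^{-2}\sum_{\{v,w\}\in W}|x_v-x_w|^2\geqslant M^{-3}|x_a|^2.$$
Since $\tau_a^2-\tau^2\leqslant\pi M^{-4}\leqslant M^{-3}$, we get
$$\|(A-A_W)x\|^2=\tau^2\|x\|^2+(\tau_a^2-\tau^2)|x_a|^2-\|A_Wx\|^2\leqslant\tau^2\|x\|^2.$$
The operator $A-A_W$ maps the span of the $u_v$ to its orthogonal complement and vanishes on that complement. So $(A-A_W)-(A-A_W)^\top$ also has norm at most $\tau$. By Lemma~\ref{lip}, we have $\|U(\Gamma,H)-C\|\leqslant2\sin(\tau/2)\leqslant\eps-M^{-6}/2$.

\textit{Step 2.} Let $g$ be a polynomial of degree less than $\lambda$. We claim that the map
\begin{equation}\label{horner}
|z\rangle|y\rangle|f\rangle\mapsto|z\rangle|y+f\,g(\omega^z)\rangle|f\rangle
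\end{equation}
on the last three registers has a circuit of size $O(\lambda n^3)$. Multiplication by a nonzero constant of $\K$ is an invertible $\F_2$-linear map, so it is a product of $O(k^2)$ CNOT gates. Multiplying by $\omega^{2^j}$ under the control of the $j$th bit of $z$, for every $j$, we implement $R:|z\rangle|y\rangle\mapsto|z\rangle|\omega^zy\rangle$ with $O(k^3)$ gates. Now apply $R^{-\lambda}$. Then, for $j=\lambda-1,\ldots,0$, apply $R$ and add to $y$ the coefficient of $Z^j$ in $g$, this addition being controlled by $f$. Horner's rule shows that the result is~\eqref{horner}.

\textit{Step 3.} We construct a circuit $B$ such that $Bu_v=u_v$ for $v\in V$ and $Bu_e=\psi_e$ for $e\in W$. By Lemma~\ref{synth}, it takes $O(Mn^2)$ gates to flip the flag on any given set of indices. First, flip it on the indices $e\in W$, apply Hadamard gates to the second register under its control, and flip it back.

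Since $W$ has rank at most $r$, there are at most $r$ polynomials $p_j$ of degree less than $\lambda$ such that $g_e=\sum_jc_{ej}p_j$ for all $e\in W$, with $c_{ej}\in\F_2$. For every $j$, flip the flag on those $e\in W$ for which $c_{ej}=1$, apply~\eqref{horner} with $g=p_j$, and flip it back. This gives $B$, and its size is $O(r\lambda n^3)$.

\textit{Step 4.} The operator $B^*CB$ fixes all standard basis vectors other than the $u_v$ with $v\in V$ and the $u_e$ with $e\in W$. By Lemma~\ref{synth}, it has a circuit of size $O(M^2n^3)=O(\lambda n^3)$. It remains to write $C=B(B^*CB)B^*$.
\end{proof}

\section{Recovering the key from a circuit}

Let $\Pi=\sum_{v\in V}u_vu_v^*$. This operator does not depend on the key, and $\tr\Pi\leqslant M$. For a given key, we say that a circuit $C$ \textit{detects} an index $\iota\in E\cup V'\cup E'$ if
$$\langle\psi_\iota,\Phi_C(\Pi)\psi_\iota\rangle\geqslant M^{-13}.$$

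\begin{lem}\label{cut}
Let $C$ be a circuit with ancillas such that $\fid(U(\Gamma,H),C)>\cos\theta-M^{-6}$. Then $C$ detects an index in $V'\cup E'$, or it detects all edges of a path from $a$ to $b$.
\end{lem}

\begin{proof}
Assume the contrary, and let $V_0$ be the set of vertices reachable from $a$ along detected edges. Then $b\notin V_0$. Consider the vector
$$x=c\sum_{v\in V_0}\frac{\tau_v}{\sin\tau_v}\,u_v,$$
where $c>0$ is chosen so that $\|x\|=1$. Its coordinate $x_a$ is the largest one, so $x_a^2\geqslant1/M$. By~\eqref{rot}, we have $U(\Gamma,H)x=y+y'$, where
$$y=\sum_{v\in V_0}x_v\cos\tau_v\cdot u_v,\qquad y'=c\sum_{v\in V_0}Au_v.$$
Since $\|y\|^2=\cos^2\tau-x_a^2\sin(\tau+\tau_a)\sin(M^{-4})$, there is a $\delta>0$ depending only on $\theta$ such that $\|y\|\leqslant\cos\tau-\delta M^{-5}$.

The signs $\sigma_{ev}$ cancel on the edges inside $V_0$. So $\psi_e$ occurs in $y'$ only if $e$ leaves $V_0$, and such an edge is not detected. Thus $y'$ is a combination of at most $3M$ vectors $\psi_\iota$ with undetected indices, and $\|y'\|\leqslant1$. Put $\rho=\Phi_C(xx^*)$. From $xx^*\preceq\Pi$ we get $\rho\preceq\Phi_C(\Pi)$, so the Cauchy--Schwarz inequality gives $\|\rho^{1/2}y'\|^2\leqslant3M\cdot M^{-13}$. Therefore,
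$$\fid(U(\Gamma,H),C)\leqslant\|\rho^{1/2}(y+y')\|\leqslant\cos\tau-\delta M^{-5}+2M^{-6}\leqslant\cos\theta+3M^{-6}-\delta M^{-5}.$$
For large $M$, this contradicts the hypothesis.
\end{proof}

\begin{lem}\label{lower}
There is an absolute constant $c_0>0$ with the following property. Assume that every path from $a$ to $b$ has rank $d$, and choose the key $H$ uniformly at random. Then, with probability at least $2/3$, every circuit $C$ of size at most $c_0d\lambda$ with ancillas satisfies $\fid(U(\Gamma,H),C)\leqslant\cos\theta-M^{-6}$.
\end{lem}

\begin{proof}
Let $S=\lfloor c_0d\lambda\rfloor$, where $c_0\leqslant1$ will be chosen later. Lemma~\ref{net} with $\zeta=M^{-14}/2$ gives a family of $2^{O(S\log M)}$ channels, which does not depend on the key. For a channel $\Phi$ in this family and an index $\iota$, let $L(\Phi,\iota)$ be the set of polynomials $g$ of degree less than $M^3$ for which the vector $x=|\iota\rangle[g]|0\rangle$ satisfies $\langle x,\Phi(\Pi)x\rangle\geqslant M^{-13}/2$. By~\eqref{overlap} and Lemma~\ref{list}, we have $|L(\Phi,\iota)|\leqslant4M^{14}$.

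Call a key \textit{bad} if some circuit $C$ violates the conclusion, and let $\Phi$ be a channel of the family that approximates $\Phi_C$. By Lemma~\ref{cut}, one of two things happens. Either $g_*\in L(\Phi,\iota)$ for some $\iota\in V'\cup E'$, or there are $d$ edges $e$ with linearly independent labels such that $g_e\in L(\Phi,e)$. In both cases, these polynomials determine the key. So every $\Phi$ accounts for at most $8M^{15}+(4M^{15})^d$ bad keys, and there are $2^{O((S+d)\log M)}$ bad keys in total.

The number of all keys is $2^{kd\lambda}\geqslant M^{17d\lambda}$. If $c_0$ is small enough, then the fraction of bad keys tends to zero as $M$ grows.
\end{proof}

\section{The main result}

\begin{proof}[Proof of Theorem~\ref{main}]
By adding unused variables and repeating clauses, we can assume that $\varphi$ has $m$ variables and $m$ clauses, with $m$ large in terms of $\eps$. We construct the graph $\Gamma$ of Theorem~\ref{path}, put $M=m^{27}$, and draw a random key $H$. The fields have polynomial order, so they and the generator $\omega$ can be found by exhaustive search.

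Next we make the matrix rational. By~\eqref{rot}, we have $U(\Gamma,H)=2(I-T)^{-1}-I$, where
$$T=\sum_{v\in V}\frac{\tan(\tau_v/2)}{\tau_v}\left((Au_v)u_v^\top-u_v(Au_v)^\top\right).$$
We compute a rational skew-symmetric matrix $T_0$ with $\|T-T_0\|\leqslant M^{-7}/2$ and output $U=2(I-T_0)^{-1}-I$. This takes polynomial time by~\eqref{dim}, and $U$ is rational and orthogonal. Both inverses have norm at most one, so $\|U-U(\Gamma,H)\|\leqslant M^{-7}$. The rounding therefore changes distances and fidelities by at most $M^{-7}$.

Let $s=\lceil c_1d\lambda n^3/m\rceil$, where $c_1$ is the constant implicit in Lemma~\ref{upper}. By~\eqref{dim}, we have $s\leqslant N$ and $M^{-6}/2-M^{-7}\geqslant1/N$. If $\varphi$ is satisfiable, then Theorem~\ref{path} and Lemma~\ref{upper} give (a).

Finally,~\eqref{dim} gives $N\leqslant2^{11}m^{945}$ and $n=O(\log m)$, so $N^{1/1000}s\leqslant c_0d\lambda$ for large $m$. If $\varphi$ is unsatisfiable, then Theorem~\ref{path} and Lemma~\ref{lower} give (b).
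\end{proof}

The fidelity thresholds in Theorem~\ref{main} are close to each other. We finish by showing that UMCSP with ancillas stays hard when they differ by a constant, although the approximation factor we obtain is then only an arbitrary constant. The proof uses a simple case of Hirahara's partial function~\cite{Hir} and replaces its unspecified values by the midpoint of two rotations.

\begin{thr}\label{const}
Fix $G\geqslant1$ and angles $0<\theta<\theta'<\min\{2\theta,\pi/4\}$. Given a rational orthogonal matrix $U$ and an integer $s$, it is NP-hard under randomized reductions to distinguish between the following cases, in which ancillas are allowed:

(a) some circuit $C$ of size at most $s$ has $\fid(U,C)\geqslant\cos\theta$;

(b) every circuit $C$ of size at most $Gs$ has $\fid(U,C)<\cos\theta'$.
\end{thr}

\begin{proof}
\textit{Step 1.} For every fixed $K\geqslant3$, it is NP-hard to decide whether a $K$-uniform hypergraph $(V,E)$ has a vertex cover of a given size $r$, or all its vertex covers are larger than $(K-2)r$; see~\cite{DGKR}. Fix $\alpha$ with $\theta'<\alpha<\min\{2\theta,\pi/4\}$ whose sine and cosine are rational, and put
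$$\mu=\sin(2\alpha-2\theta'),\qquad\nu=\mu/(2K),\qquad t=\lceil\log_2(2/\nu^2)\rceil.$$
Let $\lambda\geqslant(|V|+|E|)^2$ be a power of two that is polynomially bounded and large in terms of $K$ and $\mu$. Choose independent uniformly random vectors $h_v\in\{\pm1\}^\lambda$ for $v\in V$. For $z\in\{1,\ldots,\lambda\}^t$, let $\chi_v(z)$ be the product of the $t$ coordinates of $h_v$ listed in $z$.

Consider strings $\xi=(e,z_1,\ldots,z_K,b_1,\ldots,b_K)$, where $e=\{v_1,\ldots,v_K\}\in E$, $z_j\in\{1,\ldots,\lambda\}^t$, and $b_j=\pm1$. If the numbers $b_j\chi_{v_j}(z_j)$ are all equal, let $f(\xi)$ be their common value. Otherwise, and on bit strings that encode no such $\xi$, let $f$ be zero. The matrix $U$ acts on $\xi$ and one more qubit, and it rotates this qubit through the angle $\alpha f(\xi)$. Its order $N$ is polynomial in $\lambda$.

\textit{Step 2.} Given a cover of size $r$, put $F(\xi)=b_j\chi_{v_j}(z_j)$, where $v_j$ is the first vertex of $e$ in the cover, and put $F=1$ on the invalid strings. Then $F=f$ wherever $f\neq0$. Computing $F$ takes $t$ lookups in a table of $r\lambda$ bits and $o(\lambda/\log\lambda)$ further gates. Every Boolean function of $l$ bits has a circuit of size $O(2^l/l)$ by Lupanov's theorem~\cite{Lup}. So we can compute $F$ with ancillas, rotate the last qubit through $\alpha F(\xi)/2$, and restore the ancillas, using $s=O(tr\lambda/\log\lambda)$ gates in total. Every angle differs from the required one by $\alpha/2<\theta$, which gives (a).

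\textit{Step 3.} Assume that $C$ has size at most $S\leqslant\lambda^2$ and $\fid(U,C)\geqslant\cos\theta'$. If $f(\xi)\neq0$, then on input $|\xi\rangle|0\rangle$ the Bloch vector of the last output qubit has inner product at least $\cos2\theta'$ with $(f(\xi)\sin2\alpha,0,\cos2\alpha)$. So its first coordinate, multiplied by $f(\xi)$, is at least
$$\cos2\theta'\sin2\alpha-\sin2\theta'\cos2\alpha=\mu.$$
Apply Lemma~\ref{net} with $\zeta=\mu/2$. We obtain a family of $2^{O(S\log\lambda)}$ functions $p$ with values in $[-1,1]$, which does not depend on the $h_v$ or on $C$. One of them satisfies $p(\xi)f(\xi)\geqslant\mu/2$ whenever $f(\xi)\neq0$.

Fix this $p$ and an edge $e$, and average over the $z_j$. Changing the bits $b_j$ one at a time from $-\chi_{v_j}(z_j)$ to $\chi_{v_j}(z_j)$ increases the mean of $p$ by at least $\mu$. Hence, for some $j$ and some fixed values of all arguments other than $z_j$ and $b_j$, the function $q(z_j)=\frac12(p|_{b_j=1}-p|_{b_j=-1})$ satisfies $\mathbb{E}\,q\chi_{v_j}\geqslant\nu$. Every $p$ gives at most $KN$ functions $q$ of this form. Say that $p$ \textit{reveals} $v$ if $\mathbb{E}\,q\chi_v\geqslant\nu$ for one of them. We have shown that the vertices revealed by some $p$ in the family form a cover.

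\textit{Step 4.} Fix $q$. Among the values of $h_v$ that give $\mathbb{E}\,q\chi_v\geqslant\nu$, choose a maximal set whose pairwise inner products are at most $\lambda/2$ in absolute value. The corresponding normalized functions $\chi_v$ have inner products at most $2^{-t}\leqslant\nu^2/2$ in absolute value. Lemma~\ref{list} with $\rho=\lambda^{-t}qq^\top$ shows that the set has at most $2/\nu^2$ elements. By maximality and Hoeffding's inequality, the probability that $\mathbb{E}\,q\chi_v\geqslant\nu$ is at most $4\nu^{-2}\exp(-\lambda/8)$.

So a fixed $p$ reveals each vertex with probability at most $\exp(-\lambda/9)$, independently of the other vertices. If all covers are larger than $(K-2)r$, then $p$ reveals a cover with probability at most $2^{|V|}\exp(-(K-2)r\lambda/9)$. Take $S=\lfloor c(K-2)r\lambda/\log\lambda\rfloor$ with a small absolute constant $c>0$. The union bound over $p$ shows that, with probability at least $2/3$, no circuit as in Step~3 exists. Since $t=O(\log(K/\mu))$, we have $S\geqslant Gs$ if $K$ is large enough, which gives (b).
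\end{proof}

Both reductions depend on an error that is positive and is measured in the worst case over the input states. They do not settle the complexity of exact synthesis, or of the problems for quantum states and for single-output Boolean functions that are also posed in~\cite{CCZZ}.

\end{document}
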